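\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
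\newcommand{\cY}{\mathcal{Y}}
\newcommand{\pH}{{}^{\mathfrak p}\cH}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}

\title{Generic vanishing and the Tate conjecture for abelian covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety over a number field with a semismall map to an abelian variety $A$, for instance a smooth subvariety of $A$ or a surface of maximal Albanese dimension. For every large prime $p$ we prove the Tate conjecture, in all codimensions, for the $p$-adic cohomology of $X$ twisted by a character of $\pi_1(A)$ of order prime to $p$, provided the character avoids finitely many proper algebraic subgroups of the dual of $A$. The proof compares the Hodge filtration with the divided Frobenius in a family over the universal vectorial extension. As an application, for an arbitrary curve of genus at least two over a number field, we obtain the Mumford--Tate, Hodge and Tate conjectures for the Prym varieties of almost all its cyclic \'etale covers of degree prime to $p$.
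\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a number field, $X$ a smooth projective $K$-scheme of pure dimension $d$, and $a:X\to A$ a morphism to an abelian variety of dimension $g\geq1$. Pulling back multiplication by $N$ gives an \'etale cover $X_N\to X$, and for a prime $p\nmid N$ we have
$$H^i(X_{N,\Kb},\Qb_p)=\bigoplus_{\chi^N=1}H^i(X,\chi).$$
Here $\chi$ lies in the group $\Ch_p(A)$ of characters $\pi_1(A_{\Kb})\to\Qb_p^\times$ of finite order prime to $p$. A \emph{Tate class} is an element of $H^{2r}(X,\chi)(r)$ fixed by an open subgroup of $\Gal(\Kb/K)$. By the Tate conjecture we mean the assertion that Tate classes are linear combinations of classes of algebraic cycles on $X_{N,\Kb}$.

Generic vanishing theory \cite{GL,Sim,KW,Schn} describes the degrees in which $H^i(X,\chi)$ survives for general $\chi$. If $a$ is finite, only the middle degree survives, but this group can have a large Hodge component of type $(d/2,d/2)$. We study the following questions.
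\begin{itemize}
\item[(1)] Which Tate classes survive a general twist?
\item[(2)] Does the Tate conjecture hold for a general twist of a fixed variety?
\item[(3)] For a fixed curve $C$, how large is the Galois image on $H^1(C,\chi)$?
\end{itemize}
We answer (1) and (2) under a condition on the fibre dimensions of $a$ which covers all semismall maps, and we answer (3) for every curve of genus at least two.

Over number fields, the Tate conjecture is known for divisors on abelian varieties \cite{Fal} and for classes of varieties that can be related to abelian varieties, such as many with $h^{2,0}=1$ \cite{Moo}. Specialization arguments show that some members of a family with large monodromy have no unexpected Tate classes \cite{Ter,And}. For twisted cohomology, large monodromy was established by Lawrence--Sawin \cite{LS} and Javanpeykar--Kr\"amer--Lehn--Maculan \cite{JKLM}. These arguments need $X$ to move, and they give no information on a prescribed member. For a fixed variety, the closest work we have found in the literature bounds Mordell--Weil ranks of elliptic surfaces in towers, under additional hypotheses \cite{Fas,Sil,Ell}. In this article $X$ is fixed, the codimension is arbitrary, and nothing is assumed about the motive or the deformations of $X$.

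\subsection{Main results}
Call a subset of $\Ch_p(A)$ \emph{sparse} if it lies in a finite union of subgroups of the form
$$\{\chi:\ \chi^n \text{ is trivial on } \pi_1(A')\},$$
where $n\geq1$ and $A'\subset A_{\Kb}$ is a nonzero abelian subvariety. A property holds for \emph{almost all} $\chi$ if it holds outside a sparse set. A sparse set contains $O(N^{2g-2})$ of the $N^{2g}$ characters killed by $N$, and it is finite if $A$ is geometrically simple.

Fix $1\leq m\leq d$ and put $r=d-m$. We consider the condition
\begin{itemize}
\item[$(\mathrm F_m)$] every geometric fibre of $a$ has dimension at most $m$, and only finitely many have dimension $m$.
\end{itemize}
Let $Z$ be an $m$-dimensional irreducible component of a geometric fibre. Its preimage in $X_{N,\Kb}$ is a disjoint union of copies of $Z$. Write $[Z]_\chi\in H^{2r}(X,\chi)(r)$ for the $\chi$-component of the class of one copy.

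\begin{theorem}\label{intro1}
Assume $(\mathrm F_m)$, and let $p$ be a sufficiently large prime. For almost all $\chi\in\Ch_p(A)$, the Tate classes in $H^{2r}(X,\chi)(r)$ are spanned by the classes $[Z]_\chi$. In particular there are no nonzero ones if all fibres of $a$ have dimension less than $m$.
\end{theorem}

This is Theorem \ref{main}. Recall that $a$ is \emph{semismall} if $\dim X\times_AX=d$. Finite maps are semismall, and so are generically finite maps from surfaces.

\begin{corollary}\label{intro2}
Let $a$ be semismall, $d\geq1$, and let $p$ be a sufficiently large prime.
\begin{itemize}
\item[(1)] For almost all $\chi\in\Ch_p(A)$, the Tate conjecture holds for $H^*(X,\chi)$ in every degree.
\item[(2)] If $A$ is geometrically simple, there is an $N_0$ such that for all $N$ prime to $p$, the Tate conjecture with $\Q_p$-coefficients holds for $X_N$ if and only if it holds for $X_{\gcd(N,N_0)}$.
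\end{itemize}
\end{corollary}

For example, let $X$ be the Fano surface of a smooth cubic threefold with geometrically simple intermediate Jacobian. It embeds in its Albanese variety and $H^2(X)=\wedge^2H^1(X)$ \cite{CG}, so it satisfies the Tate conjecture by \cite{Fal}. Hence so do all the surfaces $X_N$ with $N$ prime to $pN_0$.

Now let $C$ be a smooth projective geometrically connected curve of genus $g\geq2$ over $K$, with Jacobian $J$. A character $\chi\in\Ch_p(J)$ of order $N>1$ defines a cyclic \'etale cover $C_\chi\to C_{\Kb}$. Let $P_\chi$ be its primitive Prym variety, so that $H^1(P_\chi,\Qb_p)$ is the sum of the spaces $H^1(C,\chi^u)$ for $u\in(\Z/N)^\times$. Each has dimension $2g-2$.

\begin{theorem}\label{intro3}
Let $p$ be a sufficiently large prime. For almost all $\chi\in\Ch_p(J)$ the following hold.
\begin{itemize}
\item[(1)] The derived group of the connected algebraic Galois image on $H^1(C,\chi)$ is $\mathrm{Sp}_{2g-2}$ if $C$ is hyperelliptic, and $\mathrm{SL}_{2g-2}$ otherwise.
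\item[(2)] The Mumford--Tate conjecture holds for $P_\chi$ at every prime $\ell$.
\item[(3)] The Hodge and Tate conjectures hold for all powers of $P_\chi$.
\end{itemize}
\end{theorem}

When $J$ is geometrically simple, two choices of $p$ show that (2) and (3) hold for all but finitely many cyclic \'etale covers of prime power degree.

These results do not prove the Tate conjecture for $X$ itself, since the trivial character may be exceptional. We also do not treat characters of order divisible by $p$. The exceptional set can be infinite: for $C\times C\to J\times J$ the diagonal gives a class for every character $(\chi,\chi^{-1})$. Some condition on the fibres is to be expected as well. If $\tilde A$ is an abelian surface blown up at a point, the Tate conjecture for a general twist of $\tilde A\times Y$ implies it for $Y$, which can be any smooth projective variety.

\subsection{The method}
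A Tate class lies in $\Fil^r$ of de Rham cohomology and stays there under all iterates of the divided Frobenius. Costa--Sert\"oz \cite{CS} use this to bound Picard numbers. The dual construction, the span of the Frobenius iterates of the Hodge piece, is studied for abelian schemes by Pandit \cite{Pan} through the Frobenius of the universal vectorial extension.

We impose the condition modulo $p$, for all characters at once. It defines a coherent sheaf $\cN$ on the dual abelian variety, together with a map $\cN\to V^*\cN$, where $V$ is the Verschiebung. The main point is that this map has no poles. Serre vanishing then bounds the rank of its iterates.

Several tools come from generic vanishing theory. Twisting the Deligne--Illusie morphism by torsion line bundles is an idea of Pink--Roessler \cite{PR}. The use of Saito's decomposition theorem follows Popa--Schnell \cite{PS}. The Serre vanishing step adapts an argument of Hacon \cite{Hac} and Hacon--Patakfalvi \cite{HP}.

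\subsection{Organization of the paper}
Section \ref{S-prel} collects the constructions and quoted results. Section \ref{S-dec} isolates the part of the direct image under $a$ that matters for a general twist. Section \ref{S-chain} contains the argument in characteristic $p$, and Section \ref{S-tate} deduces Theorem \ref{intro1}. Corollary \ref{intro2} and Theorem \ref{intro3} are proved in Section \ref{S-app}.

\section{Notation}
We fix embeddings of $\Kb=\Qb$ into $\C$ and $\Qb_p$, and we write
\begin{align*}
k,\ W&=\text{the field $\overline{\mathbb F}_p$ and its ring of Witt vectors},\\
B,\ \cP&=\text{the dual of $A$ and the Poincar\'e bundle on $A\times B$},\\
\varpi:B^\natural\to B&=\text{the universal vectorial extension of $B$},\\
\Sigma&=\text{the set of points of $A$ whose fibre has dimension $m$},\\
X_\Sigma&=a^{-1}(\Sigma),\\
\DD&=\text{the duality functor $R\mathcal Hom(-,\omega_A[g])$},\\
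t(\chi)&=\text{the dimension of the space of Tate classes in $H^{2r}(X,\chi)(r)$}.
\end{align*}
We write $D^b$ for the bounded coherent derived category and $\cH^i$ for cohomology sheaves. Direct and inverse images of complexes are derived. For $L\in B$ we also write $L$ for $a^*L$. Condition $(\mathrm F_m)$ is assumed in Sections \ref{S-dec}--\ref{S-tate}.

\section{Preliminaries}\label{S-prel}

\subsection{Characters and torsion line bundles}
Each $L\in B[N]$ is an eigensheaf of $[N]_*\cO_A$ for the action of $A[N]$. Its character $\chi_L$ is given by the Weil pairing. The map $L\mapsto\chi_L$ identifies the prime-to-$p$ torsion of $B(\Kb)$ with $\Ch_p(A)$. By Raynaud's theorem \cite{Ray}, a set of torsion points that is not Zariski dense lies in finitely many torsion translates of proper abelian subvarieties. So a subset of $\Ch_p(A)$ is sparse exactly when it is not Zariski dense in $B$. If $\kappa$ is the cyclotomic character and $\sigma\in\Gal(\Kb/K)$, then
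\begin{equation}\label{twisted}
\chi_L\circ\sigma^{-1}=\chi_{\kappa(\sigma)^{-1}\sigma L}.
\end{equation}

\subsection{The Fourier--Mukai transform and the vectorial extension}
Let $\Phi(\cE)=\mathrm{pr}_{B*}(\mathrm{pr}_A^*\cE\otimes\cP)$. This is an equivalence $D^b(A)\to D^b(B)$ \cite{Muk}. The scheme $B^\natural$ classifies line bundles in $B$ with an integrable connection \cite{MM}. Let $\cP^\natural$ be the universal one, pulled back to $X\times B^\natural$, and put
$$\cE^i=a_*\Omega^i_X[2r-i]\in D^b(A),\qquad
\cK^i=\mathrm{pr}_{B^\natural*}(\Omega_X^{\geq i}\otimes\cP^\natural)[2r]\in D^b(B^\natural).$$
Then $\cK^{d+1}=0$, and there are exact triangles
\begin{equation}\label{tri}
\cK^{i+1}\to\cK^i\to\varpi^*\Phi(\cE^i)\to\cK^{i+1}[1].
\end{equation}
These constructions make sense in families and commute with base change.

Suppose that $a:X\to A$ is obtained from $\Fp$ by extension of scalars to $k$. Let $F$ denote the $k$-linear Frobenius endomorphisms, and let $V:B\to B$ be the isogeny dual to $F_A$, so that $VL=F^*L$. The canonical connection on a Frobenius pullback defines a morphism
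$$\gamma:B\to B^\natural,\qquad L\mapsto(F^*L,\nabla^{\mathrm{can}}),\qquad\varpi\circ\gamma=V.$$
The projection formula and base change give
\begin{equation}\label{FV}
\Phi\circ F_*\simeq V^*\circ\Phi,\qquad
\gamma^*\cK^i\simeq\Phi(a_*F_*\Omega_X^{\geq i}[2r]).
\end{equation}

\subsection{The divided Frobenius}

\begin{proposition}[Fontaine--Messing \cite{FM}, Kato \cite{Kato}]\label{FMK}
Let $\cX$ be smooth and projective over $\Z_p$ of relative dimension $d$, with $p>2d+2$. There is a morphism
$$\delta:\Omega^r[-r]\to F_*\Omega^\bullet\quad\text{in }D^b(\cX_{\Fp})$$
with the following properties. Let $\pi:\cY\to\cX$ be finite \'etale, and let $\varphi$ be the crystalline Frobenius on $H=H^{2r}_{\dR}(\cY/\Z_p)$.
\begin{itemize}
\item[(1)] The module $\Fil^rH=H^{2r}(\cY,\Omega^{\geq r})$ is a direct summand of $H$, and there is a map $\varphi_r:\Fil^rH\to H$ with $p^r\varphi_r=\varphi$.
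\item[(2)] For $v\in\Fil^rH$, the image of $\varphi_r(v)$ in $H^{2r}_{\dR}(\cY_{\Fp})$ is obtained by applying $\pi^*\delta$ to the image of $v$ in $H^r(\cY_{\Fp},\Omega^r)$.
\item[(3)] The representation $H^{2r}(\cY_{\Qb_p},\Q_p)$ is crystalline with filtered $\varphi$-module $H[1/p]$. The comparison is compatible with automorphisms of $\cY_W$ over $\cX_W$.
\end{itemize}
\end{proposition}

We recall the construction of $\delta$, a form of the Deligne--Illusie morphism \cite{DI}, because its linearity is essential below. Embed $\cX$ in a projective space $\mathbb P$ with a Frobenius lift $\phi$. Let $I$ be the divided power ideal in the completed divided power envelope of $\cX$. The complexes $\mathcal J^i=I^{[i-\bullet]}\otimes\Omega^\bullet_{\mathbb P}$ resolve the $p$-adic completions of $\Omega_\cX^{\geq i}$, and $\phi(\mathcal J^i)\subset p^i\mathcal J^0$ for $i<p$. The map $\varphi_r$ is induced by $p^{-r}\phi$, which kills $\mathcal J^{r+1}$ modulo $p$. We obtain
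$$\Omega^r[-r]\xleftarrow{\ \simeq\ }(\mathcal J^r/\mathcal J^{r+1})\otimes\Fp\longrightarrow F_*\Omega^\bullet .$$
Both arrows are linear over the structure sheaf of $\cX_{\Fp}$, and they define $\delta$. The cover $\cY$ extends uniquely over the envelope, and $\phi$ extends uniquely to this cover. The construction for $\cY$ is thus the pullback of that for $\cX$, which gives (2).

\subsection{Known results on sheaves and torsion points}
For a complex abelian variety put $\Char(A)=\Hom(\pi_1(A),\C^\times)$.

\begin{theorem}[Kr\"amer--Weissauer \cite{KW}, Schnell \cite{Schn}]\label{GV}
Let $P$ be a perverse sheaf on a complex abelian variety $A$. The set
$$S^j(P)=\{\chi\in\Char(A):H^j(A,P\otimes\chi)\neq0\}$$
is a finite union of translates of subgroups $\Char(A/A')$, with $A'$ an abelian subvariety. For $j\neq0$ it is a proper subset of $\Char(A)$.
\end{theorem}

\begin{theorem}[Saito \cite{Sai}; see also \cite{PS}]\label{Saito}
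Over $\C$, the direct image under $a$ of the filtered $\mathcal D$-module $\cO_X$ is isomorphic, in the filtered derived category, to the sum of its shifted cohomology modules. These underlie polarizable Hodge modules, which form a semisimple category. The filtered de Rham complex of the direct image is a shift of $a_*\Omega^\bullet_X$ with the filtration $a_*\Omega_X^{\geq i}$. For a polarizable Hodge module $\cM$, the functor $\DD$ permutes the graded pieces of $\DR(\cM)$. In particular their duals lie in degrees $\leq0$.
\end{theorem}

\begin{theorem}[Serre; see \cite{Win}]\label{Serre}
For an abelian variety $B$ over a number field there is a $c\geq1$ such that, for every $u\in\hat\Z^\times$, some Galois element acts on $B_{\mathrm{tors}}$ as $u^c$.
\end{theorem}

\begin{theorem}[Chambert-Loir \cite{CL}, Yuan \cite{Yuan}]\label{equi}
Let $B/\Q$ be an abelian variety with good reduction at $p$. Let $S$ be a Galois stable, Zariski dense set of torsion points of order prime to $p$. Then the reduction of $S$ is Zariski dense in $B_k$.
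\end{theorem}

The cited theorems say that the Galois orbits of a generic sequence of torsion points converge, in the Berkovich space at $p$, to the point mass above the generic point of $B_k$. To deduce the form above, let $Z\subset B_k$ be a proper closed subset. The points of $S$ are unramified. So those that reduce into $Z$ lie in the closed tube of radius $|p|$ around $Z$, and this tube has mass zero in the limit.

\section{A decomposition of the direct image}\label{S-dec}

Over any field, $X_\Sigma$ has codimension at least $r$, so $H^j_{X_\Sigma}(X,\Omega^i)=0$ for $j<r$. The Hodge spectral sequence with supports therefore gives
\begin{equation}\label{closed}
H^{2r}_{X_\Sigma}(X,\Omega^{\geq r})\xrightarrow{\ \simeq\ }
\ker\big(\dd:H^r_{X_\Sigma}(X,\Omega^r)\to H^r_{X_\Sigma}(X,\Omega^{r+1})\big).
\end{equation}

\subsection{Characteristic zero}
We work over $\C$. The perverse sheaf $\pH^{2r}(a_*\C_X)$ is semisimple. Let $P_+$ be the sum of its simple summands of nonzero Euler characteristic, and let $s$ be the number of its skyscraper summands, counted with multiplicity. The skyscrapers all belong to $P_+$.

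\begin{lemma}\label{lower}
The skyscraper summands are supported on $\Sigma$. For every $\chi$, the classes $[Z]_\chi$ span a space of dimension at least $s$.
\end{lemma}

\begin{proof}
We may use Betti cohomology. A skyscraper summand at $x$ gives a direct summand $\C_x[-2r]$ of $a_*\C_X\otimes\chi$. It contributes a line to $H^{2r}_{a^{-1}(x)}(X,\chi)$, and these $s$ lines have independent images in $H^{2r}(X,\chi)$. Since $\dim a^{-1}(x)\leq m$, the group $H^{2r}_{a^{-1}(x)}(X,\chi)\simeq H_{2m}(a^{-1}(x),\C)$ is spanned by the $m$-dimensional components of the fibre.
\end{proof}

The next lemma is essentially contained in \cite{Schn}.

\begin{lemma}\label{codim}
Let $P$ be a simple perverse sheaf on $A$ of nonzero Euler characteristic, and let $j\neq0$. If $\chi_0\cdot\Char(A/A')\subset S^j(P)$, then $\dim A'\geq|j|+1$.
\end{lemma}

\begin{proof}
Let $f:A\to A/A'$ be the quotient and $e=\dim A'$. By Theorem \ref{GV} on $A/A'$, for general $\psi$ we have
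$$H^j(A,P\otimes\chi_0\otimes f^*\psi)=H^0\big(A/A',\pH^jf_*(P\otimes\chi_0)\otimes\psi\big).$$
So $Q=\pH^jf_*(P\otimes\chi_0)$ is nonzero, and $|j|\leq e$ by \cite[4.2.4]{BBD}. If $|j|=e$, adjunction gives a nonzero map between $P\otimes\chi_0$ and $f^*Q[e]$. The image of $f^*[e]$ is closed under subquotients \cite[4.2.6]{BBD}, so $P\otimes\chi_0$ is a pullback from $A/A'$. As $e>0$, its Euler characteristic is then zero, a contradiction.
\end{proof}

\begin{definition}\label{good}
A \emph{good splitting} for $a$, over an algebraically closed field, consists of decompositions $\cE^i=\cE^i_+\oplus\cE^i_-$ and $\cK^i=\cK^i_+\oplus\cK^i_-$, respected by the three arrows of \eqref{tri}, such that:
\begin{itemize}
\item[(a)] for all $i$ and all $j\geq1$, the locus of $L\in B$ with $H^{-j}(A,\cE^i_+\otimes L)\neq0$ has codimension at least $j+1$;
\item[(b)] for all $i$, we have $H^0(A,\cE^i_-\otimes L)=0$ for general $L\in B$;
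\item[(c)] the kernel of $\dd$ on $H^0_\Sigma(A,\cE^r_+)\subset H^r_{X_\Sigma}(X,\Omega^r)$ has dimension at most $s$.
\end{itemize}
\end{definition}

\begin{proposition}\label{goodC}
A good splitting exists over $\C$.
\end{proposition}

\begin{proof}
The isotypic components of the rational local system of a polarizable variation of Hodge structure are subvariations \cite[1.13]{Del87}. Hence the complex simple constituents of a simple Hodge module are conjugate under $\mathrm{Aut}(\C)$, and they have the same Euler characteristic. So $P_+$ underlies a Hodge module $\cM_+$, a shift of which is a direct summand in Theorem \ref{Saito}.

Thus $\DR(\cM_+)$ is a filtered direct summand of $a_*\Omega_X^\bullet[2r]$. Taking graded pieces defines $\cE^i_+$, and the complementary summand defines $\cE^i_-$. Twisting the filtered $\mathcal D$-modules by the universal connection, taking relative de Rham complexes and pushing forward to $B^\natural$ defines $\cK^i_\pm$, compatibly with \eqref{tri}.

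Give $L\in B$ its unitary connection, with monodromy $\chi$. The Hodge spectral sequence of $H^*(X,\chi)$ degenerates, and so does that of each summand. Therefore
$$\bigoplus_iH^j(A,\cE^i_+\otimes L)\simeq H^j(A,P_+\otimes\chi).$$
The unitary characters in a translate of $\Char(A/A')$ lie over a subvariety of $B$ of codimension $\dim A'$. So Lemma \ref{codim} gives (a). The complementary summand is a sum of perverse sheaves placed in nonzero degrees and perverse sheaves of Euler characteristic zero. By Theorem \ref{GV} its general twist has no $H^0$, and (b) follows in the same way.

By \eqref{closed}, the kernel in (c) is $H^0_\Sigma(A,\Fil^r\DR(\cM_+))$. Each $\DD\cE^i_+$ lies in degrees $\leq0$, so $H^{-1}_\Sigma(A,\cE^i_+)=0$ by local duality. Hence this kernel injects into $H^0_\Sigma(A,\DR(\cM_+))$. The algebraic de Rham theorem for $X$ and $X\smallsetminus X_\Sigma$ identifies the last group with
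$$H^0_\Sigma(A,P_+)=\bigoplus_{x\in\Sigma}\Hom(\C_x,P_+),$$
which has dimension $s$.
\end{proof}

\subsection{Reduction modulo $p$}

\begin{proposition}\label{goodp}
Let $K=\Q$. For all large $p$, the map $a$ has good reduction, the reduction satisfies $(\mathrm F_m)$, and it admits a good splitting over $k$ with the same integer $s$.
\end{proposition}

\begin{proof}
Choose a smooth model over some $\Z[1/M]$ all of whose fibres satisfy $(\mathrm F_m)$. The complexes $\cE^i$ and $\cK^i$ are perfect. So the finitely many projectors of Proposition \ref{goodC}, and their commutation with \eqref{tri}, are defined over a finitely generated subring $R\subset\C$. The loci in (a) and (b) are closed in $B_R$ by semicontinuity. After localizing $R$, conditions (a) and (b) hold at every geometric point of $\Spec R$.

For (c), let $\epsilon$ be the projector onto $\cE^r_+$. Over any field, local duality identifies the dual of $H^r_{X_\Sigma}(X,\Omega^i)$ with the finite dimensional space $\Gamma(A,R^ma_*\Omega^{d-i})$. The transpose of $\dd$ is $\pm\dd$, because the trace kills exact classes. So the kernel in (c) is dual to the cokernel of
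$$(\dd,\,1-\epsilon^t):\Gamma(R^ma_*\Omega^{m-1})\oplus\Gamma(R^ma_*\Omega^m)\to\Gamma(R^ma_*\Omega^m).$$
Over $R$ this is a map of finite $R$-modules. It commutes with base change, since $R^ma_*$ is the top direct image. After a further localization its cokernel is free, of rank at most $s$. Finally, $R$ has a homomorphism to $\overline{\mathbb F}_p$ for all large $p$.
\end{proof}

\section{Frobenius chains on the dual abelian variety}\label{S-chain}

In this section $a:X\to A$ is a morphism over $k$ that comes from $\Fp$. We assume that it has a good splitting, and that $B$ has an ample line bundle defined over $\Fp$ with $h^0$ prime to $p$. We fix any morphism $\delta:\Omega_X^r[-r]\to F_*\Omega_X^\bullet$ in $D^b(X)$.

For $L\in B(k)$ put
$$G(L)=H^r(X,\Omega^r\otimes L),\qquad M^i(L)=H^{2r}(X,F_*\Omega^{\geq i}\otimes L).$$
The morphism $\delta$, the inclusion $\iota:\Omega^{\geq r}\to\Omega^\bullet$ and the projection $\rho:\Omega^{\geq r}\to\Omega^r[-r]$ give linear maps
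\begin{equation}\label{zigzag}
G(L)\xrightarrow{\ \delta\ }M^0(L)\xleftarrow{\ \iota\ }M^r(L)\xrightarrow{\ \rho\ }G(VL).
\end{equation}

\begin{definition}
A \emph{Frobenius chain} of length $n$ at $L$ is a sequence of vectors $x_j\in G(V^jL)$, $0\leq j\leq n$, such that for each $j<n$ there is a $y_j\in M^r(V^jL)$ with
$$\delta x_j=\iota y_j,\qquad\rho y_j=x_{j+1}.$$
Let $e_n(L)$ be the dimension of the space of last terms $x_n$ of such chains.
\end{definition}

\begin{theorem}\label{chain}
There are an integer $n\geq1$ and a dense open subset $U\subset B$ such that $e_n(L)\leq s$ for all $L\in U(k)$.
\end{theorem}

\subsection{Two lemmas on coherent complexes}

\begin{lemma}\label{depth}
Let $\cG\in D^b(B)$. Suppose that for each $j\geq1$, the points where the derived fibre of $\cG$ has nonzero $H^{-j}$ form a set of codimension at least $j+1$. Then $\cG$ lies in degrees $\geq0$ and $\cH^0(\cG)$ is torsion free.
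\end{lemma}

\begin{proof}
Let $i$ be the least degree with $\cH^i(\cG)\neq0$, and let $x$ be an associated point of this sheaf, of codimension $c$. Then $H^i_x(\cG_x)\neq0$. By hypothesis, the minimal free complex representing $\cG_x$ lies in degrees $\geq\min(0,1-c)$. The regular ring $\cO_{B,x}$ has local cohomology only in degree $c$. Hence $i\geq\min(c,1)$. So $i\geq0$, and $i=0$ forces $c=0$.
\end{proof}

\begin{lemma}\label{vanish}
Let $\cQ\in D^b(A)$ be such that $\DD\cQ$ lies in degrees $\leq0$ and $\cH^0(\DD\cQ)$ is supported on $\Sigma$. Let $\Theta$ be an ample line bundle on $B$, defined over $\Fp$, with $h^0(\Theta)$ prime to $p$. For all large $n$, the image of
$$H^0(B,V^{n*}\Phi(\cQ)\otimes\Theta)\otimes\Theta^{-1}\to\cH^0(V^{n*}\Phi(\cQ))$$
has rank at most $\dim H^0_\Sigma(A,\cQ)$.
\end{lemma}

\begin{proof}
Dualizing the truncation triangle of $\DD\cQ$ gives a triangle $\cT\to\cQ\to\cQ'$, in which $\DD\cQ'$ lies in degrees $<0$ and $\cT=\DD\cH^0(\DD\cQ)$ is a sheaf of finite length. By local duality this length is $\dim H^0_\Sigma(A,\cQ)$, and $V^{n*}\Phi(\cT)$ is a vector bundle of that rank. It therefore suffices to show that $H^0(B,V^{n*}\Phi(\cQ')\otimes\Theta)=0$ for large $n$.

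Let $\hat\Theta=\mathrm{pr}_{A*}(\cP\otimes\mathrm{pr}_B^*\Theta)$, a vector bundle on $A$. By \eqref{FV}, the projection formula and Serre duality,
$$H^0(B,V^{n*}\Phi(\cQ')\otimes\Theta)=H^0(A,\cQ'\otimes F^{n*}\hat\Theta)
=H^0(A,\DD\cQ'\otimes F^{n*}\hat\Theta^\vee)^\vee .$$
This vanishes once $H^j(A,\cH^{-j}(\DD\cQ')\otimes F^{n*}\hat\Theta^\vee)=0$ for all $j\geq1$.

The isogeny $\lambda:B\to A$ attached to $\Theta$ has degree prime to $p$, so $\lambda^*$ is injective on coherent cohomology. It commutes with Frobenius, and $\lambda^*\hat\Theta^\vee$ is a sum of copies of $\Theta$ by \cite[Proposition 3.11]{Muk}. So $\lambda^*F^{n*}\hat\Theta^\vee$ is a sum of copies of $\Theta^{p^n}$, and Serre vanishing finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{chain}}
We first extend \eqref{zigzag} to torsion free sheaves on all of $B$. By Definition \ref{good}(a) and Lemma \ref{depth}, each $\Phi(\cE^i_+)$ lies in degrees $\geq0$ and has torsion free $\cH^0$. The same holds after pullback by the finite flat map $V$. Put
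$$\cG=\cH^0(\Phi(\cE^r_+)),\qquad\cF^i=\cH^0(\gamma^*\cK^i_+).$$
Pull back \eqref{tri} by $\gamma$. By descending induction $\gamma^*\cK^i_+$ lies in degrees $\geq0$, and there are exact sequences
$$0\to\cF^{i+1}\to\cF^i\to V^*\cH^0(\Phi(\cE^i_+)).$$
Hence $\iota:\cF^r\to\cF^0$ is injective with torsion free cokernel, and we have a map $\rho:\cF^r\to V^*\cG$. By \eqref{FV}, $\delta$ induces a morphism $\Phi(\cE^r)\to\gamma^*\cK^0$. We write $\delta:\cG\to\cF^0$ for $\cH^0$ of its component between the summands marked $+$. Define
$$\cN_0=\cG,\qquad\cN_1=\delta^{-1}(\cF^r),\qquad
\theta=\rho\circ\delta:\cN_1\to V^*\cG,\qquad
\cN_{j+1}=\theta^{-1}(V^*\cN_j).$$
This is a decreasing sequence of subsheaves. We have injections $\cG/\cN_1\hookrightarrow\cF^0/\cF^r$ and $\cN_1/\cN_{j+1}\hookrightarrow V^*(\cG/\cN_j)$, so by induction every $\cG/\cN_j$ is torsion free. The sequence therefore stabilizes at a sheaf $\cN$, and $\theta$ restricts to a morphism $\cN\to V^*\cN$. Its $n$-th iterate factors as
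\begin{equation}\label{iterate}
\theta_n:\cN\longrightarrow V^{(n-1)*}\cF^r\longrightarrow V^{n*}\cG .
\end{equation}

We claim that $\theta_n$ has rank at most $s$ for large $n$. Let $\cQ=a_*F_*\Omega^{\geq r}_X[2r]$. By \eqref{FV} and the equivalence $\Phi$, it has a direct summand $\cQ_+$ with $\Phi(\cQ_+)=\gamma^*\cK^r_+$, and the map $\rho:\cQ\to F_*\cE^r$ sends $\cQ_+$ to $F_*\cE^r_+$. The complex $\cQ$ is an iterated extension of the $F_*\cE^i$ with $i\geq r$. By Grothendieck duality and $(\mathrm F_m)$,
$$\DD F_*\cE^i=F_*a_*\Omega_X^{d-i}[d-2r+i]$$
lies in degrees $\leq r-i$. For $i=r$ its $\cH^0$ is $F_*R^ma_*\Omega^m_X$, which is supported on the Frobenius stable set $\Sigma$. So Lemma \ref{vanish} applies to $\cQ_+$. By \eqref{closed}, $\rho$ embeds $H^0_\Sigma(A,\cQ_+)$ in the kernel of Definition \ref{good}(c), whence $\dim H^0_\Sigma(A,\cQ_+)\leq s$.

Choose $\Theta$ as in Lemma \ref{vanish} with $\cN\otimes\Theta$ globally generated. The first arrow of \eqref{iterate} carries its sections into
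$$H^0(B,V^{(n-1)*}\cF^r\otimes\Theta)=H^0(B,V^{(n-1)*}\Phi(\cQ_+)\otimes\Theta).$$
The equality holds because $\Phi(\cQ_+)$ lies in degrees $\geq0$. For large $n$ these sections generate a sheaf of rank at most $s$, by the lemma. This proves the claim.

Fix $n$ so large that the claim holds and $\cN_n=\cN$. There is a dense open $U_0\subset B$ on which all cohomology sheaves of $\Phi(\cE^r)$, $\gamma^*\cK^r$ and $\gamma^*\cK^0$ are locally free. By Definition \ref{good}(b) and \eqref{tri}, we may also assume that the summands marked $-$ have no $\cH^0$ on $U_0$. For $L\in U_0(k)$, diagram \eqref{zigzag} is then the fibre at $L$ of
$$\cG\to\cF^0\leftarrow\cF^r\to V^*\cG .$$
Over $\bigcap_{j\leq n}V^{-j}(U_0)$, the tuples $(x_j,y_j)$ satisfying the chain equations are the fibrewise kernels of a map of vector bundles. On a smaller dense open $U$, this map has constant rank, and so does the projection of its kernel to the last term. At the generic point the kernel is identified with $\cN_n$ through $x_0$, and the projection is $\theta_n$. So $e_n(L)\leq s$ on $U$.\qed

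\section{Tate classes in a general twist}\label{S-tate}

Until the proof of Theorem \ref{main} we take $K=\Q$. Let $\cX$ be the model over $\Z_p$. We choose $p>2d+2$ so large that Proposition \ref{goodp} applies and the following hold.
\begin{itemize}
\item[(i)] A fixed ample line bundle on $B$ has ample reduction and $h^0$ prime to $p$.
\item[(ii)] All the sheaves $R^j\mathrm{pr}_{B*}(\Omega^i_\cX\otimes\cP)$ are locally free on an open subset $\mathcal U$ of $B_{\Z_p}$ which meets the special fibre.
\end{itemize}
For (ii), choose such a dense open subset on a model over $\Z[1/M]$; it meets all but finitely many fibres. Torsion points of order prime to $p$ are defined over $W$, and we identify them with their reductions in $B(k)$.

\subsection{The bound at $p$}

\begin{proposition}\label{local}
There is a dense open $U\subset B_k$ such that $t(\chi_L)\leq s$ for every torsion point $L$ of order prime to $p$ whose reduction lies in $U$.
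\end{proposition}

\begin{proof}
Apply Theorem \ref{chain} to the morphism $\delta$ of Proposition \ref{FMK}, obtaining $n$ and $U$. Shrink $U$ so that $V^j(U)\subset\mathcal U_k$ for $0\leq j\leq n+1$. Let $L\in U(k)$ have order $N$ prime to $p$. Let $\pi:\cY\to\cX$ be the model of $X_N$, and put $H=H^{2r}_{\dR}(\cY/\Z_p)$.

The Tate classes in $H^{2r}(X_{N,\Qb},\Q_p(r))$ form a Galois subrepresentation with finite image. It is crystalline at $p$, hence unramified there. It therefore corresponds to a subspace $T\subset\Fil^rH[1/p]$ on which $p^{-r}\varphi$ acts with finite order. Let $\Lambda=T\cap(H/\mathrm{torsion})$. By Proposition \ref{FMK}(1), $\Lambda$ lies in the image of $\Fil^rH$, so it is stable under $p^{-r}\varphi$. Thus $p^{-r}\varphi$ is an automorphism of $\Lambda$.

Extend scalars to $W$, extending $\varphi$ linearly. The group $A[N](W)$ has order prime to $p$ and acts on $H\otimes W$ and $\Lambda\otimes W$. For $L'\in B[N]$ let $H_{L'}$ and $\Lambda_{L'}$ be the $\chi_{L'}$-eigenspaces. By Proposition \ref{FMK}(3), $\Lambda_L$ has rank $t(\chi_L)$. Since $\chi_{L'}\circ F_A=\chi_{VL'}$, the map $p^{-r}\varphi$ takes $\Lambda_{L'}$ isomorphically onto $\Lambda_{VL'}$.

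We have $H_{L'}=H^{2r}(\cX_W,\Omega^\bullet\otimes L')$. For $L'=V^jL$ with $0\leq j\leq n+1$, the Hodge cohomology groups of $L'$ are free by (ii). The Hodge spectral sequence degenerates after inverting $p$, hence also over $W$, so $H_{L'}$ is free. For these $L'$ we can therefore regard $\Lambda_{L'}$ as a submodule of $\Fil^rH_{L'}$ which is saturated in $H_{L'}$.

Let $v\in\Lambda_L$ and put $v_j=\varphi_r^j(v)\in\Lambda_{V^jL}$ for $0\leq j\leq n+1$. On the special fibre, $\pi_*\pi^*\delta=\delta\otimes\pi_*\cO$ is the sum of the morphisms $\delta\otimes L'$. The target $F_*\Omega^\bullet\otimes L'=F_*(\Omega^\bullet\otimes F^*L')$ is the $\chi_{VL'}$-eigenspace of the filtered de Rham complex of $\cY_k$. So $v_j$ has an image $x_j\in G(V^jL)$, and $v_{j+1}$ has an image $y_j\in M^r(V^jL)$ with $\rho y_j=x_{j+1}$. Proposition \ref{FMK}(2) says that $\delta x_j=\iota y_j$. Hence $x_0,\dots,x_n$ is a Frobenius chain at $L$.

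Suppose that $x_n=0$. Then $\iota y_n=\delta x_n=0$. As $H\otimes k$ injects into $H^{2r}_{\dR}(\cY_k)$, saturation gives $v_{n+1}\in p\Lambda_{V^{n+1}L}$, and so $v\in p\Lambda_L$. Thus $v\mapsto x_n$ is injective on $\Lambda_L/p\Lambda_L$, and $t(\chi_L)\leq e_n(L)\leq s$.
\end{proof}

\subsection{The exceptional characters}
To return to characteristic zero we need a lemma of Manin--Mumford type. The use of homotheties for such statements goes back to Bogomolov \cite{Bog}, and the passage to $B^2$ follows Hrushovski \cite{Hru}.

\begin{lemma}\label{homothety}
Let $p\geq5$ and $c\geq1$. Let $S\subset B(k)$ be a set of torsion points of order prime to $p$, stable under $u^c$ for all $u\in\hat\Z^\times$. Then the Zariski closure of $S$ is a finite union of torsion translates of abelian subvarieties.
\end{lemma}

\begin{proof}
Write $x\in S$ as $x'+x''$, with $x'$ of odd order and $x''$ of $2$-power order. Let $S'\subset B^2$ be the set of pairs $(x',x'')$. Addition $B^2\to B$ is a closed map sending $S'$ onto $S$, so it suffices to treat $S'$. Take $u$ equal to $3$ at the prime $2$ and to $2$ elsewhere. This shows that the \'etale isogeny $\psi=([2^c],[3^c])$ permutes $S'$.

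Let $Y$ be a component of the closure of $S'$. Replacing $c$ by a multiple, we may assume $\psi(Y)=Y$. Let $B'$ be the quotient of $B^2$ by the reduced identity component of the stabilizer of $Y$, and let $Y'$ be the image of $Y$. Then $\psi$ descends to an \'etale isogeny of $B'$, and $Y'$ has finite stabilizer. The degree of $\psi^n:Y'\to Y'$ is the number of elements of $\ker\psi^n$ that stabilize $Y'$, so it is bounded in $n$.

Let $h$ be an ample class on $B'$, and put $h_1=(\psi-3^c)^*h$ and $h_2=(\psi-2^c)^*h$. These classes are nef and their sum is ample. Since $(\psi-2^c)(\psi-3^c)=0$, we have $\psi^*h_1=4^ch_1$ and $\psi^*h_2=9^ch_2$ numerically. Intersecting $Y'$ with the top power of $\psi^{n*}(h_1+h_2)$ shows that $\psi^n$ has degree at least $4^{cn\dim Y'}$ on $Y'$. So $Y'$ is a point. Hence $Y$ is a translate of an abelian subvariety, and it contains a torsion point.
\end{proof}

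\begin{theorem}\label{main}
Let $K$ be any number field, and assume $(\mathrm F_m)$. For every sufficiently large prime $p$ and almost all $\chi\in\Ch_p(A)$, the space of Tate classes in $H^{2r}(X,\chi)(r)$ has dimension $s$ and is spanned by the classes $[Z]_\chi$.
\end{theorem}

\begin{proof}
Let $S$ be the set of torsion points $L$ of order prime to $p$ with $t(\chi_L)>s$. By Lemma \ref{lower}, it suffices to show that $S$ is not Zariski dense.

First let $K=\Q$. The Galois group permutes the eigenspaces of $H^{2r}(X_{N,\Qb},\Qb_p(r))$ and preserves Tate classes. By \eqref{twisted}, $S$ is stable under $L\mapsto\kappa(\sigma)^{-1}\sigma L$. If $\sigma$ acts on torsion as $u^c$, then $\kappa(\sigma)=u^{2c}$ by the Weil pairing. So Theorem \ref{Serre} shows that $S$ is stable under all $c$-th powers in $\hat\Z^\times$.

By Proposition \ref{local}, the reduction of $S$ is not dense in $B_k$. By Lemma \ref{homothety}, it lies in a finite union of proper algebraic subgroups. The same union contains the reduction of $\hat\Z^\times\cdot S$. This last set is stable under the usual Galois action, so it is not Zariski dense, by Theorem \ref{equi}.

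For general $K$, let $X'$ be $X$ regarded as a $\Q$-scheme, and let $A'$ be the Weil restriction of $A$. Over $\Qb$ they become $\coprod_\tau X^\tau$ and $\prod_\tau A^\tau$, with $\tau$ running over the embeddings of $K$. The maps $a^\tau$, followed by the inclusions of the factors, descend to a morphism $X'\to A'$ satisfying $(\mathrm F_m)$. For a character $(\chi_\tau)_\tau$, both $t$ and $s$ are sums over $\tau$, and each summand satisfies $t\geq s$ by Lemma \ref{lower}. So the exceptional set for $X'$ contains the product of $S$ with the prime-to-$p$ torsion of the other factors. That set is not dense by the first case, so neither is $S$.
\end{proof}

\section{Applications to towers and Prym varieties}\label{S-app}

\subsection{Towers of abelian covers}
The dimension of $H^{2r}(X,\chi)$ is bounded independently of $\chi$, as one sees from a finite triangulation of $X(\C)$. Summing Theorem \ref{main} over characters gives the following.

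\begin{corollary}
Assume $(\mathrm F_m)$ and let $p$ be sufficiently large. For $N$ prime to $p$, the Tate classes and the algebraic classes in $H^{2r}(X_{N,\Kb},\Q_p(r))$ both span spaces of dimension $sN^{2g}+O(N^{2g-2})$.
\end{corollary}

\begin{proof}[Proof of Corollary \ref{intro2}]
Since $a$ is semismall, $a_*\C_X[d]$ is perverse. By Theorem \ref{GV}, $H^i(X,\chi)=0$ for $i\neq d$ and almost all $\chi$. This proves (1) for odd $d$. The points with a fibre of dimension $j$ form a set of dimension at most $d-2j$. So if $d=2m$, then $(\mathrm F_m)$ holds, and (1) follows from Theorem \ref{main}.

If $A$ is geometrically simple, there are finitely many exceptional characters. Let $N_0$ be a common multiple of their orders. The cohomology of $X_N$ is the direct sum of that of $X_{\gcd(N,N_0)}$ and of eigenspaces to which (1) applies. This proves (2).
\end{proof}

\subsection{Prym varieties}
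Let $C$ be as in Theorem \ref{intro3}. After enlarging $K$, embed $C$ in $J$ by a rational point, chosen to be a Weierstrass point if $C$ is hyperelliptic. For $j=1,2$ define
$$a_j:C^{2j}\to J,\qquad(x_1,\dots,x_j,y_1,\dots,y_j)\mapsto\sum x_i-\sum y_i .$$

\begin{lemma}\label{fibres}
The map $a_1$ satisfies $(\mathrm F_1)$, and its fibres have exactly one component of dimension $1$. If $g\geq3$, then $a_2$ satisfies $(\mathrm F_2)$. Its fibres have three components of dimension $2$ in total if $C$ is hyperelliptic, and two otherwise.
\end{lemma}

\begin{proof}
Let $W_j\subset J$ be the sum of $j$ copies of $C$. For $j\leq g-1$, a translation preserving $W_j$ preserves the theta divisor $W_{g-1}$, so it is trivial. For $j=1$ this shows that the diagonal is the only curve contracted by $a_1$.

The sum map $C^2\to W_2$ has degree two. Its fibres are finite, except for one irreducible curve $\Gamma$ when $C$ is hyperelliptic. The fibre $a_2^{-1}(z)$ maps to $W_2\cap(W_2+z)$, and each fibre of this map is a product of two fibres of the sum map. For $z\neq0$ the base has dimension at most $1$, and the product is finite except over at most two points, where it has dimension $1$. So $\dim a_2^{-1}(z)\leq1$. For $z=0$ two components dominate $W_2$, and the only other possible surface is $\Gamma\times\Gamma$.
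\end{proof}

\begin{proof}[Proof of Theorem \ref{intro3}]
Apply Theorem \ref{main} to $a_1$, and also to $a_2$ if $g\geq3$. Choose a finite union of subgroups, as in the definition of a sparse set, containing the trivial character and both exceptional sets. Let $\chi$, of order $N$, lie outside it. Then so does $\chi^u$ for every $u\in(\Z/N)^\times$. Put $H_u=H^1(C,\chi^u)$.

Let $\mathfrak g$ and $\mathfrak h$ be the trace zero parts of the Lie algebras, over $\Qb_p$, of the algebraic Galois image and of the Mumford--Tate group of $P_\chi$. Both groups contain the scalars, the first by Theorem \ref{Serre}. We have $\mathfrak g\subset\mathfrak h$ by \cite{Del82}. By \cite{Fal}, $\mathfrak g$ acts semisimply on $H^1(P_\chi)=\bigoplus H_u$ and has the same commutant as $\mathfrak h$.

By Riemann--Roch, every $H_u$ has Hodge numbers $(g-1,g-1)$. So the space of Weil classes $\bigoplus_u\det H_u$ is spanned by Hodge classes, and $\mathfrak h$ maps into $\mathfrak{sl}(H_u)$. Poincar\'e duality identifies $H_{-u}$ with the dual of $H_u$. If $C$ is hyperelliptic, then $-1$ induces an involution $w$ of $C_\chi$ exchanging $H_u$ and $H_{-u}$, and $\langle x,wy\rangle$ is a symplectic form on $H_u$ preserved by $\mathfrak h$. Let $\mathfrak s_u$ be $\mathfrak{sp}(H_u)$ in the hyperelliptic case and $\mathfrak{sl}(H_u)$ otherwise. Thus $\mathfrak h$ maps into $\mathfrak s_u$.

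(1) A nontrivial twist of $C$ has no cohomology in degrees $0$ and $2$. The K\"unneth formula therefore gives
$$H^{2j}(C^{2j},\chi^u)(j)\simeq\End(H_u)^{\otimes j}.$$
By Theorem \ref{main} and Lemma \ref{fibres} for $j=1$, the $\mathfrak g$-module $H_u$ is irreducible. So the image of $\mathfrak g$ in $\mathfrak s_u$ is nonzero and semisimple. For $g=2$ it must be $\mathfrak s_u=\mathfrak{sl}_2$.

For $g\geq3$ we argue as in Larsen's alternative \cite{Katz}. If $C$ is not hyperelliptic, the case $j=2$ shows that the $\mathfrak g$-endomorphisms of $\End(H_u)=\mathbf 1\oplus\mathfrak s_u$ form a space of dimension at most $2$. If $C$ is hyperelliptic, the bound is $3$, and $\End(H_u)=\mathbf 1\oplus\mathfrak s_u\oplus\wedge^2_0H_u$ has three nonzero summands. In both cases $\mathfrak s_u$ is an irreducible $\mathfrak g$-module. The image of $\mathfrak g$ is a nonzero submodule, so it equals $\mathfrak s_u$.

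(2) We use Ribet's argument \cite{Rib}. Both $\mathfrak g$ and $\mathfrak h$ embed in $\prod_u\mathfrak s_u$ and surject onto each simple factor. So each of them is the product of the $\mathfrak s_u$ over the equivalence classes of indices $u$ whose projections have the same kernel. Suppose $u$ and $v$ are equivalent for $\mathfrak g$. An automorphism of $\mathfrak{sl}$ or $\mathfrak{sp}$ takes the standard representation to itself or its dual. Hence $H_v\simeq H_{\pm u}$ as $\mathfrak g$-modules. Since the commutants agree, this isomorphism is $\mathfrak h$-linear, so $u$ and $v$ are equivalent for $\mathfrak h$. Thus $\mathfrak g=\mathfrak h$. This is the Mumford--Tate conjecture at $p$, and it follows at every $\ell$ by \cite[Theorem 4.3]{LP}.

(3) We have shown that $\mathfrak h$ is a product of algebras $\mathfrak{sl}$ or $\mathfrak{sp}$, acting on $H^1(P_\chi)$ by copies of their standard representations and the duals. By classical invariant theory, the invariants in tensor powers of $H^1(P_\chi)$ are generated by invariants of degree two and by determinants. The former come from divisor classes. The latter are obtained from the spaces $\det H_u$ by applying elements of $\End(P_\chi)\otimes\Qb_p$ in each tensor factor. Schoen proved that the Weil classes $\bigoplus_u\det H_u$ are algebraic for every cyclic \'etale cover \cite[\S\S2--3]{Scho}. So all Hodge classes on powers of $P_\chi$ are algebraic. The Tate conjecture follows from this and (2).
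\end{proof}

\end{document}
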